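\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}

\newcommand{\di}{\partial}
\newcommand{\dib}{\bar\partial}
\newcommand{\C}{\mathbb C}
\newcommand{\Om}{\Omega}
\newcommand{\no}[1]{\|#1\|}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\err}{\mathrm{error}}
\DeclareMathOperator{\diam}{diam}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Pro}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\theoremstyle{remark}
\newtheorem{Rem}[Thm]{Remark}

\begin{document}
\title[The Diederich--Forn\ae ss index and H\"ormander's estimate]{The Diederich--Forn\ae ss index and Sobolev regularity of the Bergman projection through H\"ormander's estimate}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $D\subset\subset\C^n$ be a smooth domain with a defining function $r$ such that $-(-r)^\delta$ is $q$-plurisubharmonic. We prove that the Bergman projections $B_k$, $k\ge q-1$, are continuous in $H^s$ for every positive integer $s$ with $2s(1-\delta)<\delta$. This contains the theorem of Pinton and Zampieri \cite{PZ14}. The proof replaces their pseudodifferential calculus by integrations by parts and one application of H\"ormander's $L^2$ estimate with weight $(-r)^{2s}$. Since the condition on $\delta$ does not involve $r$, it also follows that the $\dib$-Neumann problem is globally regular on every smooth bounded pseudoconvex domain of Diederich--Forn\ae ss index one.
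\end{abstract}
\maketitle

\section{Introduction}\label{s1}
Let $D\subset\subset\C^n$ be smooth and pseudoconvex, and let $B_k$ be the orthogonal projection of square integrable $(0,k)$-forms onto $\ker\dib$. Boas and Straube \cite{BS91} proved that $B_k$ and the $\dib$-Neumann operators $N_k$ preserve all Sobolev spaces $H^s$ if $D$ has a defining function which is plurisubharmonic at the boundary. On worm domains the conclusion is false, by Barrett \cite{B92} and Christ \cite{Ch96}. In general one has only the result of Diederich and Forn\ae ss \cite{DF77}: for some defining function $r$ and some $\delta\in(0,1]$, the function $-(-r)^\delta$ is plurisubharmonic. The supremum of these exponents $\delta$ is the index of $D$.

Kohn \cite{K99} showed that $B_0$ is continuous in $H^s$ when $\delta$ is close enough to $1$. Pinton and Zampieri \cite{PZ14} extended this to forms on $q$-pseudoconvex domains. They write $r=gr_0$ for a fixed defining function $r_0$, and assume that $-(-r)^\delta$ is $q$-plurisubharmonic and that
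\begin{equation}\label{PZ}
\begin{split}
1-\delta&\le c_1e^{-c_2s\diam^2D}\inf|g|^s,\qquad\text{or}\\
1-\delta&\le c_1e^{-c_2s\diam^2D\,\sup(1+|g'|/|g|)},
\end{split}
\end{equation}
with $c_1$ small. Their proof commutes a tangential operator of fractional order with $\dib^*$, and develops a microlocal calculus to exchange fractional powers of this operator for powers of $-r$. It also uses a descending induction on $k$, weighted $\dib$-Neumann operators, and the theorem of Boas and Straube on an exhaustion of $D$.

We give a proof which needs none of these tools, and which works under the weaker assumption
\begin{equation}\label{cond}
2s(1-\delta)<\delta
\end{equation}
(Theorem~\ref{main} and Remark~\ref{compare}). The idea is best seen for $k=0$. Let $h=B_0f$, let $X$ be the $(1,0)$ normal field with $Xr=1$ near $bD$, and put $m=2s$. The $H^s$ norm of $h$ is essentially the norm of $Y=X^mh$ in $L^2((-r)^m)$. In this space we observe two facts, each valid up to harmless errors. First, $Y$ is orthogonal to the holomorphic functions; this comes from $f-h\perp\ker\dib$ by $m$ integrations by parts. Second,
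\[
\dib Y=-m\,\theta\, Y,\qquad \theta=X\lrcorner\,\di\dib r,
\]
and $\theta$ has squared length at most $(1-\delta)/\delta$ in the metric $i\di\dib(-\log(-r))$. By H\"ormander's estimate, the distance from $Y$ to the holomorphic functions is therefore at most $(m(1-\delta)/\delta)^{1/2}$ times the norm of $Y$. Under \eqref{cond}, the two facts force $Y$ to be of the size of the errors. Forms are treated in the same way, one degree at a time.

Three classical results are used without proof: elliptic regularity for the Dirichlet problem, H\"ormander's estimate, and Kohn's theorem on smoothness up to the boundary in the strongly $q$-pseudoconvex case. Several ideas are also borrowed. The integration by parts of Proposition~\ref{bell} is a version for forms of Bell's operator \cite{Be81}. The weighted norms of harmonic functions are standard (see \cite{Li86}), and Lemma~\ref{good} is a weighted form of estimates in \cite{BS91}. Passing to harmonic data, and applying the Cauchy--Schwarz inequality to the Hessian of $-(-r)^\delta$, go back to \cite{K99} and \cite{PZ14}. The closest method is that of Berndtsson and Charpentier \cite{BC00}, who combined orthogonality in a weighted space with H\"ormander's estimate to obtain regularity for $s<\delta/2$. What we add is the application of this scheme to $X^{2s}h$, with the weight $(-r)^{2s}$.

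Among related results, Herbig and McNeal \cite{HM06} treat $q$-plurisubharmonic defining functions. Global regularity for index one was obtained by Kohn \cite{K99} and Harrington \cite{H11} under bounds on $g'/g$ as $\delta\to1$, and by Liu and Straube \cite{LS22} for domains with comparable Levi eigenvalues. The general case is stated as open in \cite{S25}; it follows at once from \eqref{cond} (Corollary~\ref{one}).

\section{The commutator and the weighted $L^2$ estimate}\label{s2}
Let $D=\{r<0\}$ be a smooth bounded domain, with $r\in C^\infty(\bar D)$ and $dr\ne0$ on $bD$. Fix $1\le q\le n-1$ and a positive integer $s$, and put $m=2s$. A $k$-form is a form of type $(0,k)$. The forms $d\bar z_J$ are orthonormal, and derivatives act on their coefficients. We write $\di_j=\di/\di z_j$, $\di_{\bar j}=\di/\di\bar z_j$, $r_j=\di_jr$, and so on. With $\iota_j$ the pointwise adjoint of $d\bar z_j\wedge$, we set
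\[
\vartheta=-\sum_j\iota_j\di_j,\qquad \iota=\sum_jr_j\iota_j,\qquad H_\psi=\sum_{j,l}\psi_{j\bar l}\,d\bar z_l\wedge\iota_j .
\]
Thus $\vartheta$ is the formal adjoint of $\dib$, $\iota$ is the adjoint of $\dib r\wedge$, and $\dib\vartheta+\vartheta\dib=-\frac14\Delta$. For real $\psi$, the eigenvalues of $H_\psi$ on $k$-forms are the sums of $k$ eigenvalues of $(\psi_{j\bar l})$.

\begin{Def}
A real $C^2$ function $\psi$ is $q$-plurisubharmonic if the $q$ smallest eigenvalues of $(\psi_{j\bar l})$ have a nonnegative sum. Equivalently, $H_\psi\ge0$ in all degrees $\ge q$.
\end{Def}

For $\mu>0$ define
\[
G_\mu=\frac1\mu H_r+\frac{1-\delta}{\mu^2}\,\dib r\wedge\iota,\qquad
\Theta_\mu=G_\mu+\frac{\delta}{\mu^2}\,\dib r\wedge\iota .
\]
If $\mu+r$ is constant, then $H_{-\mu^\delta}=\delta\mu^\delta G_\mu$ and $H_{-\log\mu}=\Theta_\mu$.

\begin{Lem}\label{strict}
Let $-(-r)^\delta$ be $q$-plurisubharmonic in $D$. After an arbitrarily small decrease of $\delta$ and a change of $r$, there is $c>0$ such that, at every point of $D$ and in all degrees $\ge q$,
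\begin{equation}\label{G}
G_\mu\ge c\,\mathrm{Id}\qquad\text{for } 0<\mu\le -r .
\end{equation}
\end{Lem}
\begin{proof}
With $\varphi=-\log(-r)$ we have $\ip{G_{-r}u}{u}=\ip{H_\varphi u}{u}-\delta|\sum_j\varphi_j\iota_ju|^2$, and this is nonnegative by assumption. Replace $r$ by $re^{-\eta|z|^2}$, hence $\varphi$ by $\varphi+\eta|z|^2$, and replace $\delta$ by $\delta'<\delta$. Since $\delta'|x+y|^2\le\delta|x|^2+C|y|^2$, the new expression is at least $(\eta-C'\eta^2)|u|^2$. For small $\eta$ this gives \eqref{G} when $\mu=-r$. The general case follows because $\mu G_\mu$ increases as $\mu$ decreases.
\end{proof}

In this section and the next we assume \eqref{G}, with $0<\delta<1$, and work on
\[
\Om=D_t=\{\lambda>0\},\qquad \lambda=-r-t,
\]
for small $t>0$. We denote by $(\cdot,\cdot)$ and $\no{\cdot}$ the product and norm of $L^2(\Om)$, and by $\no{\cdot}_j$ the norm of $H^j(\Om)$. The constants $C$, and those implied by $\lesssim$, may depend on $r,\delta,s$, but never on $t$. The $\bar D_t$ are images of $\bar D$ under diffeomorphisms tending to the identity in $C^\infty$, so the usual Sobolev and elliptic estimates hold uniformly in $t$. By \eqref{G},
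\begin{equation}\label{levi}
\ip{H_ru}{u}\ge ct|u|^2\qquad\text{on $b\Om$, if $\deg u\ge q$ and $\iota u=0$}.
\end{equation}

Fix a cut-off $0\le\chi\le1$, equal to $1$ near $bD$ and supported where $\dib r\ne0$. For small $t$, the function $(1-\chi)/\lambda$ and its derivatives are uniformly bounded on $\Om$, and $|\dib\chi|\lesssim\lambda$. Put
\[
\nu=\frac{\chi\,\dib r}{|\dib r|^2}=\sum_j\nu_jd\bar z_j,\quad X=\sum_j\nu_j\di_j,\quad L_j=\di_j-r_jX,\quad \theta=H_r\nu .
\]
Then $Xr=\chi$, $|L_j\lambda|\lesssim\lambda$, and $\theta=\sum_l\theta_ld\bar z_l$ with $\theta_l=\sum_j\nu_jr_{j\bar l}$. Differentiating $\sum_j\nu_jr_j=\chi$ gives
\begin{equation}\label{comm}
[\di_{\bar l},X]=(\chi_{\bar l}-\theta_l)X+\sum_j(\di_{\bar l}\nu_j)L_j .
\end{equation}

\begin{Lem}\label{point}
If $0<\mu\le-r$, $\deg Y=k\ge q-1$ and $\deg u=k+1$, then
\[
|\ip{\theta\wedge Y}{u}|\le\Big(\frac{1-\delta}\delta+C\mu\Big)^{1/2}|Y|\,\ip{\Theta_\mu u}{u}^{1/2}.
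\]
\end{Lem}
\begin{proof}
Let $V=\nu\wedge Y$. Since $H_r$ is a derivation for the wedge product,
\[
\theta\wedge Y=H_rV-\nu\wedge H_rY=\mu G_\mu V-\frac{1-\delta}\mu\,\dib r\wedge\iota V-\nu\wedge H_rY .
\]
We have $|\iota V|\le|Y|$, and hence $\mu^2\ip{G_\mu V}{V}\le(1-\delta+C\mu)|Y|^2$. We also have $|\ip{\nu\wedge H_rY}{u}|\le C|Y||\iota u|$. The Cauchy--Schwarz inequality for $G_\mu\ge0$ now yields
\[
|\ip{\theta\wedge Y}{u}|\le|Y|\Big((1-\delta+C\mu)^{1/2}\ip{G_\mu u}{u}^{1/2}+(1-\delta+C\mu)\frac{|\iota u|}\mu\Big).
\]
Apply Cauchy--Schwarz once more, using $\ip{\Theta_\mu u}{u}=\ip{G_\mu u}{u}+\delta\mu^{-2}|\iota u|^2$ and $(1-\delta)+(1-\delta)^2/\delta=(1-\delta)/\delta$.
\end{proof}

We use H\"ormander's estimate in the following form. \emph{Let $k+1\ge q$, and let $\varphi\in C^\infty(\bar\Om)$ satisfy $H_\varphi>0$ on $(k+1)$-forms. Let $\beta$ be a $\dib$-closed $(k+1)$-form such that $|\ip\beta u|\le\gamma\ip{H_\varphi u}{u}^{1/2}$ pointwise for all $u$, with $\gamma\in L^2(\Om)$. Then $\dib y=\beta$ has a solution with $\no{e^{-\varphi/2}y}\le\no{e^{-\varphi/2}\gamma}$.} Indeed, \eqref{levi} and \cite[Propositions 2.1.1 and 2.1.2]{Ho65} give $\int\ip{H_\varphi u}{u}e^{-\varphi}\le\int|\dib^*_\varphi u|^2e^{-\varphi}$ for closed $u$ in the domain of the weighted adjoint $\dib^*_\varphi$. The solution then comes from the usual Hahn--Banach argument.

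\begin{Pro}\label{hor}
Let $Y$ and $w$ be $k$-forms, smooth on $\bar\Om$, with $k\ge q-1$. Suppose that $\lambda^mw\perp\ker\dib$, and write $\dib Y=-m\,\theta\wedge Y+R$. Then, with $\kappa=(m(1-\delta)/\delta)^{1/2}$,
\[
|(\lambda^mw,Y)|\le\no{\lambda^sw}\Big(\kappa\no{\lambda^sY}+C\no{\lambda^{s+\frac12}Y}+C\no{\lambda^sR}\Big).
\]
\end{Pro}
\begin{proof}
Take $\mu=\lambda+\epsilon$ with $0<\epsilon\le t$, and $\varphi=-m\log\mu$. Then $H_\varphi=m\Theta_\mu\ge mc\,\mathrm{Id}$. By Lemma~\ref{point}, H\"ormander's estimate applies to $\beta=\dib Y$ with $\gamma=(\kappa+C\mu^{1/2})|Y|+C|R|$. It gives $y\in L^2(\Om)$ with $Y-y\in\ker\dib$ and $\no{\mu^sy}\le\no{\mu^s\gamma}$. Therefore
\[
|(\lambda^mw,Y)|=|(\lambda^mw,y)|\le\no{\lambda^sw}\,\no{\mu^s\gamma}.
\]
Let $\epsilon\to0$.
\end{proof}

\section{Harmonic forms and integration by parts}\label{s3}
We write $\di^\alpha$ for a product of $|\alpha|$ of the operators $\di_j,\di_{\bar j}$. The symbol $\nabla^jx$ stands for the collection of all $\di^\alpha x$ with $|\alpha|\le j$, lower orders included, and $\nabla=\nabla^1$. Elliptic regularity for the Dirichlet problem is used in the form
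\begin{equation}\label{dir}
\no x_j\lesssim\no{\Delta x}_{j-2}\qquad\text{if $x|_{b\Om}=0$ and $j\ge1$},
\end{equation}
where $H^{-1}$ is the dual of $H^1_0$.

\begin{Lem}\label{weights}
For $x\in C^\infty(\bar\Om)$ and integers $a,j\ge0$,
\begin{align}
\no x_s&\lesssim\no{\lambda^s\nabla^{2s}x},\label{hardy}\\
\no{\lambda^{a+1}\nabla x}&\lesssim\no{\lambda^ax}+\no{\lambda^{a+2}\Delta x},\label{cacc}\\
\no{\lambda^a\nabla^{j+a}x}&\lesssim\no x_j\qquad\text{if }\Delta x=0.\label{harm}
\end{align}
\end{Lem}
\begin{proof}
Integrate by parts in $(2a+1)\int\chi\lambda^{2a}|x|^2=-\int|x|^2X(\lambda^{2a+1})$, and recall that $1-\chi\lesssim\lambda$. This gives $\no{\lambda^ax}\lesssim\no{\lambda^{a+1}\nabla x}$, and \eqref{hardy} follows by iteration. Green's formula
\[
\int\psi|dx|^2=\frac12\int|x|^2\Delta\psi-\operatorname{Re}\int\psi\,\bar x\Delta x,\qquad\psi=\lambda^{2a+2},
\]
gives \eqref{cacc}. Iterating \eqref{cacc} gives \eqref{harm}.
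\end{proof}

Let $q-1\le k\le n-1$, and let $B^t_k$ be the Bergman projection of $\Om$. By \eqref{levi}, the Levi form of $b\Om$ has at least $n-q\ge n-(k+1)$ positive eigenvalues at every point. Under this condition, called $Z(k+1)$, Kohn's theorem \cite[Chapter III]{FK72} states that the $\dib$-Neumann operator $N_{k+1}$ of $\Om$ exists and preserves $C^\infty(\bar\Om)$. Hence so does $B^t_k=\mathrm{Id}-\dib^*N_{k+1}\dib$. No uniformity in $t$ is needed here.

For the rest of the section, $f$ is a $k$-form, smooth on $\bar\Om$, with
\begin{equation}\label{data}
\Delta f=0,\qquad\vartheta f=0,
\end{equation}
and we put $h=B^t_kf$ and $v=f-h$. Since $v\perp\ker\dib$, we have $\vartheta v=0$ in $\Om$ and $\iota v=0$ on $b\Om$. Thus $\dib h=0$ and $\vartheta h=0$, so that $h$ and $v$ are harmonic. Moreover $b=\iota v/\lambda$ is smooth on $\bar\Om$.

We call a nonnegative quantity an \emph{error} if, for every $\eta>0$, it is at most $\eta\no h_s+C_\eta\no f_s$, with $C_\eta$ independent of $f$ and $t$. By interpolation and $\no h\le\no f$, the norms $\no h_{s-1}$ and $\no v_{s-1}$ are errors. The geometric mean of $\no h_s$ and an error is again an error.

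\begin{Lem}\label{normal}
For $a=0,\dots,s$ we have
\[
\no{\lambda^a\nabla^{s+a}\iota v}+\no{\lambda^a\nabla^{s-1+a}b}\lesssim\no v_{s-1}.
\]
\end{Lem}
\begin{proof}
Let $p=\iota v=\lambda b$. Since $v$ is harmonic, $\Delta p$ is a first order differential operator applied to $v$. So \eqref{dir} gives $\no p_s\lesssim\no v_{s-1}$. In collar coordinates $(\xi,\lambda)$ we have $b(\xi,\lambda)=\int_0^1(\di_\lambda p)(\xi,\sigma\lambda)\,d\sigma$, and Minkowski's inequality gives $\no b_{s-1}\lesssim\no p_s$. This settles $a=0$. For $a\ge1$, \eqref{cacc} and Leibniz' rule for $p=\lambda b$ give, respectively,
\begin{align*}
\no{\lambda^a\nabla^{s+a}p}&\lesssim\no{\lambda^{a-1}\nabla^{s+a-1}p}+\no{\lambda^{a+1}\nabla^{s+a}v},\\
\no{\lambda^a\nabla^{s+a-1}b}&\lesssim\no{\lambda^{a-1}\nabla^{s+a-1}p}+\no{\lambda^{a-1}\nabla^{s+a-2}b}.
\end{align*}
The term in $v$ is $\lesssim\no v_{s-1}$ by \eqref{harm}, and we conclude by induction on $a$.
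\end{proof}

\begin{Lem}\label{good}
If $|\alpha|=m-1$, then $\no{\lambda^s\di_{\bar j}\di^\alpha h}$ and $\no{\lambda^sL_j\di^\alpha h}$ are errors.
\end{Lem}
\begin{proof}
The form $x=\di^\alpha h$ satisfies $\dib x=0$ and $\vartheta x=0$. By \eqref{harm},
\begin{equation}\label{x}
\no{\lambda^sx}\lesssim\no h_{s-1},\qquad\no{\lambda^{s-1}x}+\no{\lambda^s\nabla x}\lesssim\no h_s .
\end{equation}
Expanding $|\dib x|^2=0$ gives $\sum_j|\di_{\bar j}x|^2=\sum_{j,l}\ip{\iota_j\di_{\bar l}x}{\iota_l\di_{\bar j}x}$. Multiply by $\lambda^m$ and integrate by parts twice. There are no boundary terms because $m\ge2$, and the terms containing $\vartheta x$ vanish. We get
\[
\sum_j\no{\lambda^s\di_{\bar j}x}^2=\int_\Om\ip{H_{\lambda^m}x}{x}\lesssim\no{\lambda^{s-1}\iota x}^2+\no{\lambda^sx}\,\no{\lambda^{s-1}x}.
\]
Now $|\iota x|\lesssim|\nabla^{m-1}f|+|\nabla^{m-1}\iota v|+|\nabla^{m-2}h|$, so $\no{\lambda^{s-1}\iota x}$ is an error by \eqref{harm} and Lemma~\ref{normal}. Together with \eqref{x}, this proves the first assertion. Since $|L_j\lambda|\lesssim\lambda$, two more integrations by parts give
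\[
\no{\lambda^sL_jx}^2\le\no{\lambda^s\bar L_jx}^2+C\no{\lambda^sx}\,\no{\lambda^s\nabla x}.
\]
As $\bar L_j$ is a combination of the $\di_{\bar l}$, the second assertion follows.
\end{proof}

The next statement carries the orthogonality of $v$ over to the weighted space.

\begin{Pro}\label{bell}
There is a $k$-form $w$, smooth on $\bar\Om$, such that $\lambda^mw\perp\ker\dib$ and $\no{\lambda^s(w-X^mh)}$ is an error.
\end{Pro}
\begin{proof}
For any smooth form $x$ we have
\begin{equation}\label{alg}
\begin{gathered}
\vartheta(\lambda^jx)=\lambda^j\vartheta x+j\lambda^{j-1}\iota x,\qquad\iota(\nu\wedge x)=\chi x-\nu\wedge\iota x,\\
-\vartheta(\nu\wedge x)=Xx+\nu\wedge\vartheta x+Ax,
\end{gathered}
\end{equation}
where $A$ is a smooth matrix. Define
\[
W_0=v,\qquad W_{j+1}=W_j-\frac1{j+1}\,\vartheta(\lambda\,\nu\wedge W_j).
\]
The form $\lambda\,\nu\wedge W_j$ vanishes on $b\Om$. Hence every $W_j$ is orthogonal to $\ker\dib$, and $\vartheta W_j=0$. We claim that
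\begin{equation}\label{wj}
W_j=\lambda^jw_j,\qquad j!\,w_j=X^jv+P_{j-1}(v,b).
\end{equation}
Here $P_{-1}=0$, and $P_j$ denotes any linear differential operator of order $\le j$ whose coefficients are smooth on $\bar\Om$, uniformly in $t$.

The claim is trivial for $j=0$; assume it for $j$. Since $\vartheta v=0$ and $[\vartheta,X^j]$ has order $\le j$, we have $\vartheta w_j=P_j(v,b)$. We also have $\iota w_j/\lambda=P_j(v,b)$: this form equals $b$ if $j=0$, and it equals $-\vartheta w_j/j$ if $j\ge1$, because $\vartheta W_j=0$. By \eqref{alg},
\[
W_{j+1}=\lambda^{j+1}\Big(\frac{1-\chi}\lambda\,w_j+\nu\wedge\frac{\iota w_j}\lambda+\frac{Xw_j+\nu\wedge\vartheta w_j+Aw_j}{j+1}\Big).
\]
All terms in the parenthesis other than $Xw_j/(j+1)$ are of type $P_j(v,b)$. This proves \eqref{wj} for $j+1$.

Take $w=-m!\,w_m$. Then $w-X^mh=-X^mf-P_{m-1}(v,b)$. By \eqref{harm} and Lemma~\ref{normal}, $\no{\lambda^s(w-X^mh)}\lesssim\no f_s+\no v_{s-1}$.
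\end{proof}

\section{Plurisubharmonic powers of a defining function and $H^s$-regularity}\label{s4}

\begin{Thm}\label{main}
Let $D\subset\subset\C^n$ be a smooth domain with a smooth defining function $r$ such that $-(-r)^\delta$ is $q$-plurisubharmonic in $D$, where $0<\delta\le1$. Let $s$ be a positive integer with $2s(1-\delta)<\delta$. Then $B_k$ is continuous in $H^s(D)$ for every $k\ge q-1$.
\end{Thm}

\begin{Rem}\label{compare}
This contains the main theorem of \cite{PZ14} (Definition 4.1 and Theorem 4.2 of the arXiv version). The first alternative in \eqref{PZ} is used there with $|g|\le1$; without a normalization it could be met just by multiplying $g$ by a large constant. So both alternatives give $1-\delta\le c_1e^{-c_3s}$, with $c_3=c_2\diam^2D$. Our condition reads $(2s+1)(1-\delta)<1$, and $(2s+1)e^{-c_3s}<1+1/c_3$. It therefore holds, whatever $s$ is, once the small constant $c_1$ is at most $c_3/(1+c_3)$. The inequality actually used in the proof in \cite{PZ14} carries a further factor $s^2$. It gives $s^2(1-\delta)\le c_1$, and then $c_1<\frac13$ suffices.
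\end{Rem}

\begin{proof}[Proof of Theorem~\ref{main}]
As $B_n=\mathrm{Id}$, we may take $k\le n-1$. By Lemma~\ref{strict} we may assume \eqref{G}, while keeping $\kappa^2=2s(1-\delta)/\delta<1$. We first prove that on $\Om=D_t$, uniformly for small $t>0$,
\begin{equation}\label{unif}
\no{B^t_kf}_s\lesssim\no f_s\qquad\text{for all }f\in C^\infty(\bar\Om).
\end{equation}

\smallskip\noindent
{\bf (a)} \emph{Reduction to harmonic data.} Solve $-\frac14\Delta U=f$ with $U|_{b\Om}=0$, and let $F$ be the harmonic form with the same boundary values as $\dib U$. By \eqref{dir}, $\no U_{s+2}+\no F_{s+1}\lesssim\no f_s$. In the decomposition
\[
f=\dib\vartheta U+\vartheta(\dib U-F)+\vartheta F,
\]
the first term belongs to $\ker\dib$. The second is orthogonal to $\ker\dib$, because $\dib U-F$ vanishes on $b\Om$. Hence $B^t_kf=\dib\vartheta U+B^t_k\vartheta F$. Since $\vartheta F$ satisfies \eqref{data}, it is enough to prove \eqref{unif} under the assumption \eqref{data}.

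\smallskip\noindent
{\bf (b)} \emph{The estimate.} Let $h=B^t_kf$ and $Y=X^mh$. Since $\di_j=r_jX+L_j$, every derivative of order $m$ is a smooth combination of $X^m$, of the operators $L_j\di^\alpha$ and $\di_{\bar j}\di^\alpha$ with $|\alpha|=m-1$, and of derivatives of lower order. By \eqref{hardy}, \eqref{harm} and Lemma~\ref{good},
\begin{equation}\label{hY}
\no h_s\lesssim\no{\lambda^sY}+\err .
\end{equation}
Next, $\dib Y=\sum_ld\bar z_l\wedge[\di_{\bar l},X^m]h$ because $\dib h=0$, and $[\di_{\bar l},X^m]=m[\di_{\bar l},X]X^{m-1}$ modulo operators of order $m-1$. So \eqref{comm} gives $\dib Y=-m\,\theta\wedge Y+R$, with
\[
|R|\lesssim\lambda|Y|+|\nabla^{m-1}h|+\sum_{j,\;|\alpha|=m-1}|L_j\di^\alpha h| .
\]
By \eqref{harm}, $\no{\lambda^{s+1}Y}\lesssim\no h_{s-1}$ and $\no{\lambda^sY}\lesssim\no h_s$. Thus $\no{\lambda^{s+\frac12}Y}$ is an error, by Cauchy--Schwarz, and so is $\no{\lambda^sR}$, by \eqref{harm} and Lemma~\ref{good}.

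Let $w$ be given by Proposition~\ref{bell}. Proposition~\ref{hor} yields
\[
\no{\lambda^sw}^2=(\lambda^mw,Y)+(\lambda^mw,w-Y)\le\no{\lambda^sw}\big(\kappa\no{\lambda^sY}+\err\big).
\]
Consequently
\[
\no{\lambda^sY}\le\no{\lambda^sw}+\err\le\kappa\no{\lambda^sY}+\err .
\]
All these norms are finite and $\kappa<1$, so $\no{\lambda^sY}$ is an error. By \eqref{hY}, $\no h_s$ is itself an error. Taking $\eta=\frac12$ in the definition of an error proves \eqref{unif}.

\smallskip\noindent
{\bf (c)} \emph{Exhaustion.} Let $f\in C^\infty(\bar D)$, and let $h_t$ be $B^t_k(f|_{D_t})$, extended by zero to $D$. Along a sequence $t\to0$, the forms $h_t$ converge weakly in $L^2(D)$ to a form $h$. Then $\dib h=0$, and \eqref{unif} gives $\no h_{H^s(D)}\lesssim\no f_{H^s(D)}$. If $\phi\in L^2(D)$ is $\dib$-closed, then $\int_{D_t}\ip{f-h_t}{\phi}=0$, and in the limit $\int_D\ip{f-h}{\phi}=0$. Hence $h=B_kf$. The theorem follows from the density of $C^\infty(\bar D)$ in $H^s(D)$.
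\end{proof}

\begin{Cor}\label{one}
Let $D\subset\subset\C^n$, $n\ge2$, be a smooth pseudoconvex domain of Diederich--Forn\ae ss index one. Then $B_k$, $0\le k\le n$, and $N_k$, $1\le k\le n$, are continuous in $H^\sigma(D)$ for every real $\sigma\ge0$.
\end{Cor}
\begin{proof}
Theorem~\ref{main}, with $q=1$, applies for every positive integer $s$, and interpolation gives all $\sigma\ge0$. The statement on $N_k$ follows from \cite{BS90}, where it is proved that $N_k$ is continuous in all $H^\sigma$ if and only if $B_{k-1}$, $B_k$ and $B_{k+1}$ are.
\end{proof}

\begin{Rem}
The index is sometimes defined by asking that $\psi=-(-r)^\delta$ be plurisubharmonic only near $bD$. This makes no difference. Take a smooth convex nondecreasing function $\tau$, equal to the identity near $0$ and constant on $(-\infty,-\epsilon]$. For small $\epsilon$, $\tau\circ\psi$ is plurisubharmonic in $D$, and we replace $r$ by $-(-\tau\circ\psi)^{1/\delta}$.
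\end{Rem}

\begin{Rem}
The bound $s<\frac{\delta}{2(1-\delta)}$ cannot be improved by more than a factor $2$. A worm domain with total winding $\omega$ has index $\delta=\pi/(\pi+\omega)$ by \cite{L19}, and by \cite{B92} its projection $B_0$ does not preserve $H^s$ for $s\ge\pi/\omega=\delta/(1-\delta)$.
\end{Rem}

\end{document}
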